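\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\res}{\mathbin{\upharpoonright}}

\title[Two colors when the continuum is $\aleph_2$]{Two colors on an uncountable set of reals when the continuum is $\aleph_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from a measurable cardinal, we construct a model of $2^{\aleph_0}=\aleph_2$ in which every coloring of the pairs of reals with finitely many colors takes at most two values on the pairs from some uncountable set. So $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent with the least value of the continuum that $\mathrm{ZFC}$ does not exclude. This settles the case $2^{\aleph_0}=\aleph_2$ of a problem of Erd\H{o}s.
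\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
For cardinals $\lambda,\mu$ and natural numbers $l<k$, write $\lambda\to[\mu]^2_{k,l}$ if every $c:[\lambda]^2\to k$ takes at most $l$ values on $[H]^2$ for some $H\subseteq\lambda$ of size $\mu$. We omit $l$ when $l=k-1$.
\end{definition}

Color a pair of reals according to whether a fixed well-ordering agrees on it with the usual order. Sierpi\'nski \cite{Sierpinski} observed that both colors appear on every uncountable set. Erd\H{o}s asked whether the same can be achieved with three colors (see \cite[Problem 474]{Bloom}). Under $\mathrm{CH}$ it can \cite{EHR}. Shelah \cite{Sh1} proved, relative to large cardinals, that $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent. The continuum is very large in that model, as it is in the later models of \cite{Sh4}. Recently Shelah \cite{Sh26} removed the large cardinals and brought the continuum below $\aleph_\omega$, obtaining for instance $2^{\aleph_0}=\aleph_6$ together with $\aleph_5\to[\aleph_1]^2_{k,2}$ for all finite $k$. Two theorems of $\mathrm{ZFC}$ limit how far one can go:
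\begin{enumerate}
\item Todor\v{c}evi\'c \cite{Todorcevic} showed that $[\omega_1]^2$ can be colored with $\aleph_1$ colors so that all of them appear on every uncountable set;
\item Galvin and Shelah \cite{GS} showed that $[\mathbb R]^2$ can be colored with $\aleph_0$ colors so that all of them appear on every set of size $2^{\aleph_0}$.
\end{enumerate}

The known consistency proofs need enough room to make the names for the colors of all pairs from a large set look alike. There is no such room in $\omega_2$. Each $\beta<\omega_2$ has an injection $e_\beta:\beta\to\omega_1$, and the color of $\alpha<\beta$ may depend on $e_\beta(\alpha)$, which is different for each $\alpha$.

More is known when the set sought is countable. Raghavan and Todor\v{c}evi\'c \cite{RT} used large cardinals to reduce any finite coloring of $[\mathbb R]^2$ to two colors on a homeomorphic copy of the rationals, and Inamdar \cite{Inamdar} then did this in $\mathrm{ZFC}$. In additive Ramsey theory, Zhang \cite{Zhang} showed that after adding $\beth_\omega$ Cohen reals, every finite coloring of $\mathbb R$ is constant on $X+X$ for some infinite $X$.

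For uncountable sets, the following question, recorded in \cite{Bloom}, has to our knowledge remained open.
\begin{quote}
Is $2^{\aleph_0}\to[\aleph_1]^2_3$ consistent with $2^{\aleph_0}=\aleph_2$?
\end{quote}
We show that it is.

\begin{theorem}\label{main}
Suppose that $\kappa$ is measurable and that $\diamondsuit$ holds on $\{\gamma<\kappa:\cf(\gamma)=\omega_1\}$. Then there is a proper $\kappa$-c.c.\ forcing extension in which $2^{\aleph_0}=\aleph_2=\kappa$ and the following hold.
\begin{enumerate}
\item\label{part1} $\aleph_2\to[\aleph_1]^2_{k,2}$ for every finite $k\geq 3$.
\item\label{part2} For every well-ordering of $\mathbb R$ and every finite coloring of $[\mathbb R]^2$, there is an uncountable set on which the color of a pair depends only on whether the well-ordering agrees on it with the usual order.
\end{enumerate}
\end{theorem}

\begin{remark}
The diamond hypothesis adds no consistency strength. Over a model of $\mathrm{GCH}$ it is forced by the usual Easton support iteration that adds a Cohen subset to every inaccessible up to and including $\kappa$, and this keeps $\kappa$ measurable. By the results above, neither the value $\aleph_2$ nor the number of colors can be lowered, and the set cannot be asked to have size $\aleph_2$. We do not know whether a large cardinal is necessary.
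\end{remark}

Our starting point is the copying argument of \cite{Zhang}. There, names for colors are confined to countably many Cohen coordinates, and a condition that decides the colors at a top point is copied to a lower point whose coordinates are still untouched. By genericity, some lower point imitates the top one. We take the critical point of an ultrapower embedding as the top point and copy for $\omega_1$ steps. Genericity alone no longer produces the homogeneous set, so we force it by finite approximations, in the spirit of \cite{Sh1}.

These new posets then occur in the names of later colorings. Lemma \ref{locally} shows that, seen from any inaccessible stage, the iteration still behaves locally like Cohen forcing, so copying remains possible. The obstacle posed by $e_\beta$ is removed by letting a fresh Cohen coordinate select among countably many extensions of the collapsing part of a condition (Lemma \ref{basic}(3)).

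Several other ingredients are borrowed. The mixed support collapse is Mitchell's \cite{Mitchell}, and reductions into countable models are used as in his work on strong genericity \cite{Mitchell2}. Saturated pairs come from \cite{RT}. That a subalgebra of a Cohen algebra can be badly placed in it is the theme of Koppelberg and Shelah \cite{KS}.

\begin{notation}
Smaller conditions are stronger, and we write $c(\alpha,\beta)$ only for $\alpha<\beta$. Fix a normal measure $U$ on $\kappa$ and put $\theta=(2^\kappa)^+$. Fix sets $S_\gamma\subseteq V_\gamma$, for $\gamma<\kappa$ of cofinality $\omega_1$, such that every $S\subseteq V_\kappa$ satisfies $S\cap V_\gamma=S_\gamma$ for stationarily many $\gamma$.
\end{notation}

\section{The proof of Theorem \ref{main}}

Part (\ref{part2}) follows from part (\ref{part1}). Apply the latter to the product of the given coloring with Sierpi\'nski's. Both of Sierpi\'nski's colors appear on the resulting set, so each is paired there with just one of the given colors. The rest of the paper proves part (\ref{part1}).

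\begin{definition}[The iteration]
Call $\nu<\kappa$ \emph{collapsing} if it is a successor cardinal of $V$ above $\omega_1$. We define an iteration $\langle \PP_\gamma,\dot\QQ_\nu:\gamma\le\kappa,\ \nu<\kappa\rangle$. If $\nu$ is collapsing, then $\dot\QQ_\nu$ names the countably closed collapse $\mathrm{Col}(\omega_1,\nu)$. Certain $\nu$ of cofinality $\omega_1$ will be declared \emph{active} in Definition \ref{iterand}. At all other coordinates, $\dot\QQ_\nu$ is Cohen forcing $\omega^{<\omega}$.

A condition in $\PP_\gamma$ is a function $x$ whose domain consists of countably many collapsing and finitely many other coordinates below $\gamma$, with $\Vdash x(\nu)\in\dot\QQ_\nu$ for each $\nu\in\dom x$. We put $y\le x$ if $\dom y\supseteq\dom x$ and $y\res\nu\Vdash y(\nu)\le x(\nu)$ for all $\nu\in\dom x$.

A condition is \emph{pure} if all of its coordinates are collapsing, and it is a \emph{finite part} if none is. Every condition is the union, written $(p,u)$, of a finite part $p$ and a pure condition $u$. For pure $u$ and $q$, write $u\le^*q$ if $\dom u\supseteq\dom q$ and $\Vdash u(\nu)\le q(\nu)$ for all $\nu\in\dom q$.
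\end{definition}

We write $G_\delta$ for the $\PP_\delta$-generic filter and $\PP_{\delta\gamma}\in V[G_\delta]$ for the quotient of $\PP_\gamma$. If $\PP_\delta$ is proper, then countable sets of ordinals in $V[G_\delta]$ are covered by countable sets from $V$. The factor lemma \cite[\S5]{Baumgartner} then identifies $\PP_{\delta\gamma}$ with the iteration of the same posets along $[\delta,\gamma)$, with the same kind of supports, as computed in $V[G_\delta]$. We always make this identification and use the terminology above for $\PP_{\delta\gamma}$. Properness is established inductively in Lemma \ref{locally}.

\begin{definition}[Plans]\label{plan}
Let $\cf(\gamma)=\omega_1$, and let $\dot c$ be a $\PP_\gamma$-name for a function from $[\gamma]^2$ to $\omega$. A \emph{plan} for $\dot c$ consists of:
\begin{itemize}
\item an increasing sequence $\langle\alpha_\xi:\xi<\omega_1\rangle\in V$, cofinal in $\gamma$, such that $\dot c(\alpha_\zeta,\alpha_\xi)$ is determined by $G_{\alpha_{\xi+1}}$ whenever $\zeta<\xi$;
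\item $\PP_{\alpha_0}$-names for a preorder $D$ on $\omega$ with largest element $0$, for a symmetric relation $R$ on $D$, and for a set $\Gamma$ of at most two colors;
\item for each $\xi$, a $\PP_{\alpha_{\xi+1}}$-name for a set $g_\xi\subseteq D$.
\end{itemize}
Put $\BB_\xi=\PP_{\alpha_\xi\alpha_{\xi+1}}$. A finite $s\subseteq\omega_1$ \emph{fits} $v\in D$ if for each $\zeta\in s$ there is $a\in g_\zeta$ with $a\,R\,v$. For finite $s\subseteq\xi$, a condition in $\BB_\xi$ \emph{serves} $(v,s)$ if it forces that $v\in g_\xi$ and that $\dot c(\alpha_\zeta,\alpha_\xi)\in\Gamma$ for all $\zeta\in s$. We require the following to be forced, the last two in $V[G_{\alpha_\xi}]$ for every $\xi$.
\begin{enumerate}[label=\textbf{P.\arabic*}]
\item\label{P1} If $a\,R\,b$, then $a$ and $b$ are incompatible, and $a'\,R\,b'$ for all $a'\le a$ and $b'\le b$. Every element of $D$ has two $R$-related extensions.
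\item\label{P2} If $s\subseteq\xi$ fits $v$, then some condition in $\BB_\xi$ serves $(v,s)$.
\item\label{P3} If $w\in\BB_\xi$ forces $v\in g_\xi$, then there are $b\le v$ and a finite $J\subseteq\xi$ such that, whenever $b'\le b$ and $s\subseteq\xi\setminus J$ fits $b'$, some extension of $w$ serves $(b',s)$.
\end{enumerate}
\end{definition}

\begin{definition}[The active stages]\label{iterand}
An ordinal $\gamma<\kappa$ of cofinality $\omega_1$ is \emph{active} if $S_\gamma$ is a $\PP_\gamma$-name $\dot c$ as above that has a plan. In that case choose one plan. In $V[G_\gamma]$, let $\QQ_\gamma$ consist of the triples $(L,s,J)$ such that:
\begin{enumerate}
\item $L$ is a finite nonempty subset of $D$ whose distinct members are $R$-related;
\item $s$ and $J$ are disjoint finite subsets of $\omega_1$;
\item $c(\alpha_\zeta,\alpha_\xi)\in\Gamma$ for all $\zeta<\xi$ in $s$;
\item there is an injection $\pi:s\to L$, called a \emph{placement}, with $\pi(\xi)\in g_\xi$ for all $\xi\in s$.
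\end{enumerate}
Put $(L',s',J')\le(L,s,J)$ if $s'\supseteq s$, $J'\supseteq J$, and every member of $L$ has an extension in $L'$. The largest condition is $(\{0\},\emptyset,\emptyset)$.
\end{definition}

This completes the definition of $\PP=\PP_\kappa$. From now on ``the iteration'' includes the chosen plans.

\begin{claim}\label{leaves}
Let $\gamma$ be active.
\begin{enumerate}
\item Every $(L,s,J)\in\QQ_\gamma$ has an extension $(L',s,J)$, with a placement $\pi'$, such that every member of $L$ has an extension in $L'\setminus\ran\pi'$.
\item $\PP_{\gamma+1}$ adds an unbounded $H\subseteq\gamma$ with $c[[H]^2]\subseteq\Gamma$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Let $\pi$ be a placement, $\xi\in s$ and $v=\pi(\xi)$. Suppose that $w\in\BB_\xi$ forces $v\in g_\xi$. Take $b$ from \ref{P3}, and $R$-related $a,a'\le b$ from \ref{P1}. By \ref{P3} with the empty set, some extension of $w$ forces $a\in g_\xi$. So by genericity there are $R$-related $a,a'\le v$ with $a\in g_\xi$. Replace $v$ by $a$ and $a'$, and put $\pi'(\xi)=a$. Do this for each $\xi\in s$.

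(2) Let $H$ consist of the $\alpha_\xi$ such that $\xi$ belongs to the second component of some condition in the generic filter. Given a condition in $\PP_{\gamma+1}$, use (1) to extend it so that its restriction $m$ to $\gamma$ decides its last coordinate to be $(L,s,J)$, and decides a placement that omits some $v\in L$. Take any $\xi$ above $s\cup J$ with $m\in\PP_{\alpha_\xi}$. Then $m$ forces that $s$ fits $v$. By \ref{P2}, some extension of $m$ forces that $(L,s\cup\{\xi\},J)$ is a condition.
\end{proof}

We next analyze the quotients. Until the end of the proof of Lemma \ref{locally}, $\delta$ is either $0$ or inaccessible, $\delta\le\gamma\le\kappa$, and we work with $\PP_{\delta\gamma}$ in $V[G_\delta]$.

\begin{lem}\label{basic}
Let $q$ be pure.
\begin{enumerate}
\item The order $\le^*$ is countably closed.
\item If $x\le q$ has finite part $p$, then $(p,u)\le x$ for some pure $u\le^*q$.
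\item Suppose that $\delta$ is inaccessible, $\gamma\ge\delta+\omega_1$, and $x_n\le q$ for $n<\omega$. Then there are a pure $u\le^*q$ and pairwise incompatible finite parts $p_n$ such that $(p_n,u)\le x_n$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take names for unions at each coordinate. For (2), let $\nu\in\dom x$ be collapsing. Let $u(\nu)$ name $x(\nu)$ if this extends $q(\nu)$, and $q(\nu)$ otherwise, reading missing values as trivial. Induction on $\nu$ gives $(p,u)\res\nu\le x\res\nu$.

For (3), use (2) to find $u_n\le^*q$ with $(p_n',u_n)\le x_n$, where $p_n'$ is the finite part of $x_n$. The coordinates in $[\delta,\delta+\omega_1)$ are Cohen coordinates and precede all collapsing coordinates of $\PP_{\delta\gamma}$. Choose one of them, $\nu_0$, outside the domains of all the $p_n'$. For $\nu\in\bigcup_n\dom u_n$, let $u(\nu)$ name $u_n(\nu)$, where $n$ is the first value of the Cohen real added at $\nu_0$. Let $p_n$ be $p_n'$ together with the condition $\langle n\rangle$ at $\nu_0$.
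\end{proof}

\begin{definition}
Let $N$ be a countable elementary submodel of $H_\theta^{V[G_\delta]}$ containing $\delta$, $\gamma$, $G_\delta$ and the iteration.
\begin{enumerate}
\item A pure condition $t$ is \emph{$N$-complete} if for every $\le^*$-dense set $E\in N$ of pure conditions there is $u\in E\cap N$ with $t\le^*u$.
\item Let $t$ be $N$-complete and $m\le t$. A finite part $p\in N$ is a \emph{reduction} of $m$ if $(p',t)$ is compatible with $m$ for every finite part $p'\in N$ with $(p',t)\le p$.
\end{enumerate}
\end{definition}

By Lemma \ref{basic}(1), every pure condition in $N$ has an $N$-complete $\le^*$-extension. If $t$ is $N$-complete and $\bar\gamma\in N\cap[\delta,\gamma]$, then $t\res\bar\gamma$ is $N$-complete for $\PP_{\delta\bar\gamma}$.

\begin{lem}\label{decide}
Let $t$ be $N$-complete, $p\in N$ a finite part, and $E\in N$ a dense subset of $\PP_{\delta\gamma}$. Then there are a finite part $p'\in N$ and $x\in E\cap N$ such that $(p',t)$ extends both $p$ and $x$.
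\end{lem}

\begin{proof}
Consider the pure $u$ for which there are $p'$ and $x\in E$ with $(p',u)\le p,x$. They form a $\le^*$-dense set: given $u_0$, extend $(p,u_0)$ into $E$ and apply Lemma \ref{basic}(2). So $t\le^*u$ for such a $u\in N$, and the witnesses can be found in $N$.
\end{proof}

If $p$ is a reduction of $m$, then so is any finite part $p'\in N$ with $(p',t)\le p$. Lemma \ref{decide} therefore has the following consequence.
\begin{itemize}
\item[$(\ast)$] Suppose that $m$ has a reduction, extends finitely many given conditions from $N$, and forces finitely many given statements with parameters in $N$. Then $m$ has a reduction $p$ such that $(p,t)$ extends those conditions and forces those statements.
\end{itemize}
Indeed, we can make $(p,t)$ decide each statement, and either extend or be incompatible with each condition. Since $(p,t)$ is compatible with $m$, only the desired outcomes can occur.

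\begin{lem}\label{locally}
If $t\in\PP_{\delta\gamma}$ is $N$-complete, then every $m\le t$ has a reduction. Moreover, $\PP_\gamma$ is proper.
\end{lem}

\begin{proof}
The second assertion follows from the first with $\delta=0$. Given $(p,u)\in N$, take an $N$-complete $t\le^*u$. By Lemma \ref{decide}, every extension of $(p,t)$ is compatible with a member of $E\cap N$ for each dense $E\in N$.

We prove the first assertion by induction on $\gamma$, for all $\delta$ at once. The case $\gamma=\delta$ is trivial. We may extend $m$ at will, since a reduction of an extension of $m$ is a reduction of $m$. We use the following observation.
\begin{itemize}
\item[$(\dagger)$] Let $p$ be a finite part with $\dom p\cap\dom m\subseteq\bar\gamma$. If $(p,t)\res\bar\gamma$ is compatible with $m\res\bar\gamma$, then $(p,t)$ is compatible with $m$.
\end{itemize}
To see this, append to a common extension below $\bar\gamma$ the values of $p$ and $m$ at the remaining coordinates.

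Suppose that $\gamma$ is a limit. Choose $\bar\gamma\in N\cap[\delta,\gamma)$ such that all coordinates of $m$ in $[\bar\gamma,\sup(N\cap\gamma))$ are collapsing. The domain of a finite part in $N$ is a subset of $N$. So by $(\dagger)$, any reduction of $m\res\bar\gamma$ is a reduction of $m$.

We now pass from $\gamma$ to $\gamma+1$. Let $m\in\PP_{\delta,\gamma+1}$ and write $m_0=m\res\gamma$. If $\gamma$ is collapsing, any reduction of $m_0$ works, by $(\dagger)$. If $\gamma$ is a Cohen coordinate, extend $m_0$ to decide $m(\gamma)$, and append the decided value to a reduction of $m_0$.

It remains to treat an active $\gamma$. Then $\delta<\gamma$, and the plan at $\gamma$ belongs to $N$. Put
\[
\xi_0=N\cap\omega_1,\qquad \gamma^*=\sup(N\cap\gamma)=\sup_{\xi<\xi_0}\alpha_\xi .
\]
Extend $m_0$ to decide that $m(\gamma)$ is $(L,s,J)$, and to decide a placement $\pi$. Let $s^+=s\setminus\xi_0$. For $\xi\in s^+$ put $w_\xi=m_0\res[\alpha_\xi,\alpha_{\xi+1})$. Then $m_0\res\alpha_\xi$ forces that $w_\xi$ forces $\pi(\xi)\in g_\xi$. Going through $s^+$ from the top down, extend $m_0\res\alpha_\xi$ to decide witnesses $b_\xi\le\pi(\xi)$ and $J_\xi$ to \ref{P3} for $w_\xi$ and $\pi(\xi)$. Each step leaves unchanged the blocks $w_\xi$ already treated.

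Let $\bar L$ be obtained from $L$ by replacing $\pi(\xi)$ with $b_\xi$ for each $\xi\in s^+$, and put
\[
\bar r=(\bar L,\ s\cap\xi_0,\ \bar J),\qquad \bar J=\Bigl(\xi_0\cap\Bigl(J\cup\bigcup_{\xi\in s^+}J_\xi\Bigr)\Bigr)\setminus s .
\]
Then $\bar r\in N$, and $m_0$ forces $\bar r\in\QQ_\gamma$. Let $\dot r\in N$ name $\bar r$ if this is a condition, and the largest condition otherwise. Let $\bar p$ be a reduction of $m_0$. We show that $\bar p\cup\{(\gamma,\dot r)\}$ is a reduction of $m$.

Let $p'\in N$ be a finite part such that $(p',t)$ extends this condition. By Lemma \ref{decide} we may assume that $(p',t)\res\gamma$ decides $p'(\gamma)$ to be a triple $r'=(L',s',J')\in N$. Thus $s'\cup J'\subseteq\xi_0$. We shall build a generic filter containing both $m$ and $(p',t)$.

By the choice of $\bar p$, there is a generic $G_{\gamma^*}$ containing $m_0\res\gamma^*$ and $(p',t)\res\gamma^*$. The domain of $p'\res\gamma$ lies below $\gamma^*$, and $m\le t$. So every continuation $G_\gamma$ of $G_{\gamma^*}$ that contains $m_0$ also contains $(p',t)\res\gamma$, and in it $r'\le\bar r$ are conditions of $\QQ_\gamma$.

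The objects $D$, $R$, $\Gamma$, the sets $g_\zeta$ for $\zeta<\xi_0$, and the colors $c(\alpha_\zeta,\alpha_\eta)$ for $\zeta<\eta<\xi_0$ are all determined by $G_{\gamma^*}$. So we may apply Claim \ref{leaves}(1) to $r'$ in $V[G_{\gamma^*}]$. It gives $(L'',s',J')\le r'$, a placement $\pi''$, and for each $\xi\in s^+$ some
\[
v_\xi\in L''\setminus\ran\pi''\quad\text{with}\quad v_\xi\le b_\xi .
\]
The $v_\xi$ are distinct, because the $b_\xi$ are pairwise incompatible. The set $s'\setminus s$ fits each $v_\xi$, as witnessed by $\pi''$. It is also disjoint from each $J_\xi$, since $s'\cap\bar J=\emptyset$.

Now continue the generic filter below $m_0$, going through $s^+$ in increasing order. On reaching $\alpha_\xi$, use \ref{P3} to choose an extension of $w_\xi$ that serves $(v_\xi,s'\setminus s)$, and continue below that extension. In the resulting $V[G_\gamma]$, the triple
\[
(L'',\ s\cup s',\ J\cup J')
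\]
belongs to $\QQ_\gamma$. Its last two components are disjoint by the choice of $\bar J$. A placement is obtained by extending $\pi''$ with $\xi\mapsto v_\xi$. Pairs from $s$ and pairs from $s'$ have colors in $\Gamma$, and we have just arranged this for the remaining pairs. The triple extends both $(L,s,J)$ and $r'$. Hence $m$ and $(p',t)$ are compatible.
\end{proof}

\begin{remark}
Lemma \ref{locally} makes no claim about quotients over an active stage. The proof depends on the blocks $[\alpha_\xi,\alpha_{\xi+1})$ for $\xi\geq\xi_0$ lying above $\delta$, where they can still be extended.
\end{remark}

With the usual choice of names, $\PP_\gamma\in V_\kappa$ for $\gamma<\kappa$. The $\Delta$-system lemma then shows that $\PP$ is $\kappa$-c.c. So $\omega_1$ and $\kappa$ are preserved, and the collapsing coordinates make $\kappa=\aleph_2$. The Cohen coordinates and a count of nice names give $2^{\aleph_0}=\kappa$.

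Fix $k<\omega$ and a nice $\PP$-name $\dot c\subseteq V_\kappa$ for a function from $[\kappa]^2$ to $k$. By Claim \ref{leaves}(2), it suffices to find an active $\gamma$ such that $S_\gamma$ names the restriction of $\dot c$ to $[\gamma]^2$. We construct a plan by copying conditions from a top point.

Let $j:V\to M$ be the ultrapower by $U$, and let $G$ be $\PP$-generic. The first $\kappa$ stages of $j(\PP)$ form $\PP$. Let $\BB\in M[G]$ be the quotient, and write $\dot c_\infty(\alpha)$ for the $\BB$-name of $j(\dot c)(\alpha,\kappa)$. The model $M[G]$ is closed under countable sequences in $V[G]$. By elementarity, Lemmas \ref{basic}, \ref{decide} and \ref{locally} apply to $\BB$ in $M[G]$.

We work in $V[G]$. A subset of $\kappa$ is \emph{null} if it is disjoint from a member of $U$, and \emph{positive} otherwise. ``Almost all'' means all outside a null set. By the chain condition, a countable union of null sets is null.

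\begin{claim}\label{copy}
Let $\tau_i=[f_i]_U$, for $i<n$, be $\PP$-names in $M$. If $M[G]\models\varphi(\tau_0^G,\dots,\tau_{n-1}^G)$, then for almost all $\alpha$,
\[
V[G_\alpha]\models\varphi\bigl(f_0(\alpha)^{G_\alpha},\dots,f_{n-1}(\alpha)^{G_\alpha}\bigr).
\]
\end{claim}

\begin{proof}
Some $m\in G$ forces the statement over $M$. The poset $\PP$ is represented by $\alpha\mapsto\PP_\alpha$, and $m\in V_\kappa$ by a constant function. Apply \L o\'s's theorem.
\end{proof}

This passage replaces $\kappa$, $G$, $\BB$, $j(\dot c)$ by $\alpha$, $G_\alpha$, $\PP_{\alpha\kappa}$, $\dot c$. It fixes every object that has a name in $V_\kappa$. It also assigns to each $x\in\BB$ a \emph{copy} $x^\alpha\in\PP_{\alpha\kappa}$, well defined for almost all $\alpha$. Let $A_x$ be the set of $\alpha$ such that $x^\alpha$ belongs to the generic filter induced by $G$. If $x'\le x$, then $A_{x'}\setminus A_x$ is null.

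\begin{claim}\label{positive}
Each $A_x$ is positive. If $Z\cap A_x$ is positive, then $A_{x'}\setminus Z$ is null for some $x'\le x$.
\end{claim}

\begin{proof}
Let $A\in U$. Any condition in $\PP$ belongs to $\PP_\alpha$ for all large $\alpha\in A$, and can then be extended by the name for $x^\alpha$. By genericity, $A_x$ meets $A$.

Let $\dot Z$ name $Z$. If $x$ forced $\kappa\notin j(\dot Z)$, then $Z\cap A_x$ would be null by Claim \ref{copy}. So some $x'\le x$ forces $\kappa\in j(\dot Z)$, and Claim \ref{copy} shows that $x'$ is as required.
\end{proof}

\begin{definition}[after \cite{RT}]
Let $x,y\in\BB$ and $i<k$. The pair $(x,y)$ is \emph{$i$-saturated} if for every $y'\le y$ and for almost all $\alpha\in A_x$, some extension of $y'$ forces $\dot c_\infty(\alpha)=i$. For $\Gamma\subseteq k$, say that $x$ and $y$ are \emph{$\Gamma$-related} if each of $(x,y)$ and $(y,x)$ is $i$-saturated for some $i\in\Gamma$.
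\end{definition}

Both properties are preserved when $x$ and $y$ are extended.

\begin{claim}\label{saturation}
There are $x^*\in\BB$ and $\Gamma\subseteq k$ with $|\Gamma|\le2$ such that every $z\le x^*$ has two $\Gamma$-related extensions.
\end{claim}

\begin{proof}
Suppose that $(x,y)$ is not $i$-saturated. By Claim \ref{positive} there are $x'\le x$ and $y'\le y$ such that $y'\Vdash\dot c_\infty(\alpha)\ne i$ for almost all $\alpha\in A_{x'}$. This cannot be repeated for all $k$ colors in turn, since the final set $A_{x'}$ is positive. So every pair can be extended to a saturated one. Applying this to $(z,z)$, and then to the reverse of the resulting pair, we see that every $z$ has two $\Gamma$-related extensions for some $\Gamma$ of size at most two. There are only finitely many such $\Gamma$. If the claim failed, successive extensions would produce a $z$ for which all of them fail.
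\end{proof}

Write $x^*=(p^*,u^*)$. The models $N_\xi$ below are countable elementary submodels of a large $H_\chi^{V[G]}$ containing all the objects fixed so far. Lemma \ref{locally} applies to them through their intersections with $H_{j(\theta)}^{M[G]}$. Choose $N_0$, and choose an $N_0$-complete $q_0\le^*u^*$.

Let $D$ be the set of finite parts $v\in N_0$ with $(v,q_0)\le p^*$. Order it by declaring $v'$ to extend $v$ if $(v',q_0)\le v$. Put $a\,R\,b$ if $(a,q_0)$ and $(b,q_0)$ are incompatible and $\Gamma$-related.

\begin{claim}
$D$ and $R$ satisfy \ref{P1}.
\end{claim}

\begin{proof}
Only the last clause needs proof. Fix $v\in D$. Let $E\in N_0$ be the set of pure $u$ such that one of the following holds:
\begin{enumerate}
\item no pure $u'\le^*u$ satisfies $(v,u')\le x^*$;
\item there are incompatible finite parts $a,b$ such that $(a,u)$ and $(b,u)$ extend $v$ and are $\Gamma$-related.
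\end{enumerate}
This set is $\le^*$-dense. Indeed, if $(v,u')\le x^*$, take $\Gamma$-related extensions of $(v,u')$ and combine them by Lemma \ref{basic}(3). So $q_0\le^*u$ for some $u\in E\cap N_0$. As $(v,q_0)\le x^*$, the second alternative holds for $u$. Its witnesses $a,b\in N_0$ are $R$-related extensions of $v$ in $D$.
\end{proof}

When $D$ occurs in a plan or as a parameter in Claim \ref{copy}, we identify it with $\omega$, sending $p^*$ to $0$. Then $D$, $R$ and $\Gamma$ have names in $V_\kappa$.

We now choose $N_\xi$, $q_\xi$, $\alpha_\xi$ and $g_\xi$ by recursion on $\xi<\omega_1$. As in Definition \ref{plan}, the $g_\xi$ determine which finite sets fit a given $v\in D$. Call a condition in $\BB$ \emph{good on $s$} if it forces $\dot c_\infty(\alpha_\zeta)\in\Gamma$ for all $\zeta\in s$. The requirements are as follows.
\begin{enumerate}[label=(\roman*)]
\item The $N_\xi$ form a continuous increasing chain, and $\alpha_\xi\in N_{\xi+1}$. The $q_\xi$ are pure and $\le^*$-decreasing, and $q_\xi$ is $N_\xi$-complete.
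\item $g_\xi=\{v\in D:\alpha_\xi\in A_{(v,q_\xi)}\}$, computed from a fixed function that represents a name for the map $v\mapsto(v,q_\xi)$.
\item Suppose that $p\in N_\xi$ is a finite part, $v\in D$, $(p,q_\xi)\le v$, and $\{\xi\}$ fits $v$. Then there is a finite part $p'\in N_{\xi+1}$ such that $(p',q_{\xi+1})$ extends $p$ and is good on $\{\xi\}$.
\end{enumerate}
At a limit $\xi$, take the union of the models and any $\le^*$-lower bound of the earlier $q_\zeta$. Before describing the successor step, we show that the top point satisfies the analogues of \ref{P2} and \ref{P3}.

\begin{claim}\label{top}
Suppose that $N_\xi$, $q_\xi$ and all earlier objects have been chosen. Let $v\in D$.
\begin{enumerate}
\item If $s\subseteq\xi$ fits $v$, then some extension of $(v,q_\xi)$ is good on $s$.
\item If $w\le(v,q_\xi)$, then there are $b\le v$ in $D$ and a finite $J\subseteq\xi$ such that, whenever $b'\le b$ in $D$ and $s\subseteq\xi\setminus J$ fits $b'$, some common extension of $w$ and $b'$ is good on $s$.
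\end{enumerate}
\end{claim}

\begin{proof}
Applying (iii) to the elements of $s$ in increasing order gives the following.
\begin{itemize}
\item[$(\ddagger)$] Suppose that $\eta\le\xi$, that $p\in N_\eta$ is a finite part, that $a\in D$ and $(p,q_\eta)\le a$, and that $s\subseteq[\eta,\xi)$ fits $a$. Then there is a finite part $p'\in N_\xi$ such that $(p',q_\xi)$ extends $(p,q_\eta)$ and is good on $s$.
\end{itemize}
The case $\eta=0$, $p=a=v$ is (1). We prove (2) by induction on $\xi$.

If $\xi=0$, let $J=\emptyset$, and use $(\ast)$ to find a reduction $b\in N_0$ of $w$ with $(b,q_0)\le v$. If $\xi=\eta+1$, then $w\le(v,q_\eta)$. Take the witnesses given by the induction hypothesis at $\eta$, and add $\eta$ to $J$.

Let $\xi$ be a limit. Take a reduction $p\in N_\xi$ of $w$ with $(p,q_\xi)\le v$, and choose $\eta<\xi$ with $p\in N_\eta$. Since $(p,q_\xi)\le(v,q_\eta)$, the induction hypothesis at $\eta$ gives $b$ and $J\subseteq\eta$ for the condition $(p,q_\xi)$. We check that they work for $w$.

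Let $b'\le b$, and let $s\subseteq\xi\setminus J$ fit $b'$. Some common extension $w_1$ of $(p,q_\xi)$ and $b'$ is good on $s\cap\eta$. As $w_1\le q_\eta$, we may apply $(\ast)$ in $N_\eta$. This gives a finite part $p_1\in N_\eta$ such that $(p_1,q_\eta)$ extends $p$ and $b'$ and is good on $s\cap\eta$. By $(\ddagger)$ there is $p_2\in N_\xi$ such that $(p_2,q_\xi)$ extends $(p_1,q_\eta)$ and is good on $s\setminus\eta$. Since $p$ is a reduction of $w$, the conditions $(p_2,q_\xi)$ and $w$ are compatible. Any common extension is as required.
\end{proof}

For the successor step, call $\alpha<\kappa$ \emph{acceptable at $\xi$} if both of the following hold.
\begin{enumerate}[label=(\alph*)]
\item In $V[G_\alpha]$, the statements \ref{P2} and \ref{P3} hold for $\xi$, with $\alpha$ in place of $\alpha_\xi$, with $\PP_{\alpha\kappa}$ in place of $\BB_\xi$, and with ``$v\in g_\xi$'' read as ``$(v,q_\xi)^\alpha$ belongs to the generic filter''.
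\item Whenever $p\in N_\xi$ is a finite part, $a\,R\,v$, $(p,q_\xi)\le v$ and $\alpha\in A_{(a,q_\xi)}$, some extension of $(p,q_\xi)$ forces $\dot c_\infty(\alpha)\in\Gamma$.
\end{enumerate}

\begin{claim}\label{acceptable}
Almost all $\alpha$ are acceptable at $\xi$. Any acceptable ordinal can be taken as $\alpha_\xi$.
\end{claim}

\begin{proof}
Claim \ref{top} is a statement about $\BB$ in $M[G]$. It implies the analogues of \ref{P2} and \ref{P3}, because a condition that forces $(v,q_\xi)$ into the generic filter has an extension below $(v,q_\xi)$. The parameters $D$, $R$, $\Gamma$ and $\langle\alpha_\zeta,g_\zeta:\zeta<\xi\rangle$ have names in $V_\kappa$, so Claim \ref{copy} gives (a) for almost all $\alpha$. For (b), the pair $((a,q_\xi),(p,q_\xi))$ extends $((a,q_0),(v,q_0))$, and hence is $i$-saturated for some $i\in\Gamma$. There are only countably many triples $(p,a,v)$ to consider.

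Now let $\alpha_\xi$ be acceptable, and define $g_\xi$ by (ii). List the countably many extensions given by (b) as $\langle x_n:n<\omega\rangle$, taking $x_n=q_\xi$ if there are none. Apply Lemma \ref{basic}(3) to obtain $u\le^*q_\xi$ and finite parts $p_n$. Choose $N_{\xi+1}\supseteq N_\xi$ containing $\alpha_\xi$, $u$ and every $p_n$, and then an $N_{\xi+1}$-complete $q_{\xi+1}\le^*u$. Requirements (i)--(iii) hold.
\end{proof}

\begin{claim}\label{finish}
There is an active $\gamma$ such that $S_\gamma$ names the restriction of $\dot c$ to $[\gamma]^2$.
\end{claim}

\begin{proof}
We run the recursion in $V$, choosing actual ordinals $\alpha_\xi$ and $\PP$-names for the other objects. Names and representing functions are chosen by means of a fixed well-ordering.

Suppose that $\vec\alpha=\langle\alpha_\zeta:\zeta<\xi\rangle$ has been chosen. By Claim \ref{acceptable} and the chain condition, there is a single set $\sigma(\vec\alpha)\in U$ all of whose members are forced to be acceptable at $\xi$. Remove an initial segment from it, so that each remaining $\alpha$ lies above $\vec\alpha$ and is large enough for $D$, $R$, $\Gamma$, the $g_\zeta$ for $\zeta<\xi$, and the values $\dot c(\alpha_\eta,\alpha_\zeta)$ for $\eta<\zeta<\xi$ to have $\PP_\alpha$-names. For countable sequences that do not arise in this way, put $\sigma(\vec\alpha)=\kappa$.

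Since $\kappa$ is inaccessible, there is a club of $\gamma<\kappa$ such that:
\begin{itemize}
\item $\dot c\cap V_\gamma$ is a $\PP_\gamma$-name for the restriction of $\dot c$ to $[\gamma]^2$;
\item $\sigma(\vec\alpha)\cap\gamma$ is unbounded in $\gamma$ for every countable sequence $\vec\alpha$ bounded in $\gamma$.
\end{itemize}
Take $\gamma$ in this club with $\cf(\gamma)=\omega_1$ and $S_\gamma=\dot c\cap V_\gamma$. We can then choose $\alpha_\xi\in\sigma(\langle\alpha_\zeta:\zeta<\xi\rangle)\cap\gamma$, for $\xi<\omega_1$, so that the sequence is cofinal in $\gamma$.

This sequence, with the names for $D$, $R$, $\Gamma$ and the $g_\xi$, is a plan for $S_\gamma$. We have already verified \ref{P1}. Clause (a) gives \ref{P2} and \ref{P3} with $\PP_{\alpha_\xi\kappa}$ in place of $\BB_\xi$. The set $g_\xi$ and the colors $c(\alpha_\zeta,\alpha_\xi)$ are determined by $G_{\alpha_{\xi+1}}$, so a condition that serves a pair still does so after restriction to $[\alpha_\xi,\alpha_{\xi+1})$. Thus \ref{P2} and \ref{P3} hold as stated, and $\gamma$ is active.
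\end{proof}

For $\gamma$ as in Claim \ref{finish}, Claim \ref{leaves}(2) applies to whichever plan was chosen at $\gamma$. It gives an unbounded $H\subseteq\gamma$ on whose pairs $c$ takes at most two values. Since $\cf(\gamma)=\omega_1$ and $\PP$ is proper, $H$ is uncountable in $V[G]$. This proves Theorem \ref{main}.

\end{document}
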